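\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[subsection]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}

\def\bC{\mathbb{C}}\def\bR{\mathbb{R}}\def\bQ{\mathbb{Q}}\def\bZ{\mathbb{Z}}
\def\bK{\mathbb{K}}\def\bL{\mathbb{L}}\def\bM{\mathbb{M}}\def\bS{\mathbb{S}}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cC{\mathcal{C}}\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}\def\cM{\mathcal{M}}\def\cZ{\mathcal{Z}}
\def\fm{\mathfrak{m}}\def\eps{\varepsilon}
\newcommand{\mb}{\mathcal{M}_{\mathrm{B}}}
\DeclareMathOperator{\Trop}{Trop}\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\ab}{ab}\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Lie}{Lie}

\title{Absolute sets of higher rank and their initial tori}
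\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Budur and Wang showed that closed absolute sets of rank one local systems are finite unions of torsion-translated subtori. We extend this theorem to all ranks. A subvariety $Z$ of a character variety has a tropicalization in the Hitchin base, and initial varieties consisting of rank one local systems on spectral curves. If $Z$ is absolute and its eigenvalues at infinity are fixed roots of unity, we show that the tropicalization is a complex algebraic cone of dimension $\frac12\dim Z$, and that the general initial variety is a finite union of torsion-translated subtori of dimension $\dim Z$. On projective varieties we also prove a translated-subtorus theorem for jump loci of any rank with coefficients in any field. In particular, these loci have even dimension in every characteristic.
\end{abstract}

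\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $X$ be a smooth complex algebraic variety and $\mb(X,r)$ the moduli space of semi-simple local systems of rank $r$. An automorphism $\sigma$ of $\bC$ acts on regular flat connections, and so turns $S\subset\mb(X,r)(\bC)$ into $S^\sigma\subset\mb(X^\sigma,r)(\bC)$. For a subfield $F\subset\bC$, the set $S$ is {\bf absolute $F$-constructible} if every $S^\sigma$ is constructible and defined over $F$; see \cite{BW}, and \cite[\S4]{BLW} for this form of the definition.

Budur and Wang proved that the usual functors on constructible complexes produce absolute sets. Their structure theorem \cite[Theorem 1.3.1]{BW} says that, for $r=1$, an absolute $\bar\bQ$-constructible set is a Boolean combination of torsion-translated subtori. The projective case is due to Simpson \cite{Si93}, and extensions within rank one are in \cite{EK,Le,PT}. We ask: {\it what does this theorem become when $r>1$?}

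The answer conjectured in \cite{BW} included the density of local systems of geometric origin, which was disproved by Landesman and Litt \cite{LL}. Structure theorems are known for tori and abelian varieties \cite{BW}, for cohomologically rigid local systems \cite{BLW}, and for rank two jump loci on projective varieties \cite{Tr}. We know of none for general absolute sets, even on a curve of genus two. We show that the subtori persist in every rank, with the right dimension and with torsion translations. They live on spectral curves.

\subsection{Initial varieties}\label{subIni}
Let $k$ be an algebraically closed field. Let $C=\bar C\setminus D$ be a smooth connected complex curve, with $\bar C$ projective and $D$ possibly empty. Let $\cM(C,r)$ be the moduli space over $k$ of semi-simple local systems of rank $r$ with unipotent monodromy around $D$. The Hitchin base is the complex vector space
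$$\cA=\bigoplus_{i=1}^rH^0\big(\bar C,\Omega_{\bar C}^{\otimes i}((i-1)D)\big),$$
with $\bC^*$ acting with weight $i$ on the $i$-th summand. For $b\in\cA$, let $\Sigma_b^\circ$ be the reduced spectral curve in $T^*C$ with its fibers over the branch points removed. Let $\Sigma_b$ be its smooth completion.

Let $L$ be a point of $\cM(C,r)$ over a field with a real valuation trivial on $k$. Harmonic maps to buildings attach to $L$ a point $b=h(L)\in\cA$, and local decompositions of $L$ indexed by the sheets of $\Sigma_b^\circ$. The determinants of the summands form, to leading order, a rank one local system on $\Sigma_b^\circ$. Over the field of Hahn series $\bK=k((t^\bR))$, the leading coefficients of its monodromy give a character
$$\ini(L)\in\mb(\Sigma_b^\circ,1)=\Hom(H_1(\Sigma_b^\circ,\bZ),k^*).$$
The construction is in Section \ref{secH}. For a closed subvariety $Z\subset\cM(C,r)$, let $\Trop(Z)\subset\cA$ be the set of all $h(L)$ with $L$ a valued point of $Z$. The {\bf initial variety} $\ini_bZ$ is the Zariski closure of $\{\ini(L)\mid L\in Z(\bK),\ h(L)=b\}$. For $r=1$ these are the usual notions of tropical geometry.

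\begin{defn}\label{defLin}
An irreducible $Z$ is {\bf spectrally linear} if:
\begin{enumerate}
\item $\Trop(Z)$ is a $\bC^*$-invariant closed algebraic subvariety of $\cA$, of pure dimension $\frac12\dim Z$.
\item For $b$ in a dense Zariski open subset of $\Trop(Z)$, the variety $\ini_bZ$ is a non-empty finite union of translates of a subtorus of dimension $\dim Z$. This subtorus is the image of $\mb(Q_b,1)$ for an abelian variety $Q_b$, a quotient of the Jacobian of $\Sigma_b$.
\end{enumerate}
\end{defn}

In rank one, a spectrally linear $Z$ is itself a translated subtorus and equals its initial varieties, see \ref{subOne}.

\subsection{Absolute sets} The main result is the following.

\begin{thrm}\label{thrmA}
Let $X$ be a smooth complex algebraic variety, $r\ge1$, and $S\subset\mb(X,r)(\bC)$ an absolute $\bC$-constructible set. Let $f:C\to X$ be a morphism from a smooth curve such that $f^*S\subset\cM(C,r)$.
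\begin{enumerate}
\item Every irreducible component of the closure of $f^*S$ is spectrally linear.
\item If $S$ is absolute $\bar\bQ$-constructible, the translates in Definition \ref{defLin} are translates by torsion points.
\end{enumerate}
\end{thrm}

If $X$ is projective, one can take for $C$ a general linear section, and then $f^*$ is injective. For any $X$ and $S$, the theorem applies to the subset $S_n\subset S$ where the eigenvalues at infinity are $n$-th roots of unity, with $f^*$ a finite map. For absolute $\bar\bQ$-constructible $S$ the union of the $S_n$ is Zariski dense in $S$, by \cite[\S1.4]{BBT}. We recover the rank one theorem in this way in \ref{subOne}.

\subsection{Arbitrary coefficients}
In positive characteristic the definition of absoluteness is not available, but the natural functors are. Let $X$ be projective and $\cF\in D^b_c(X^{m+m'},k)$. We call
$$J(L)=\dim H^i\big(X^{m+m'},\,\cF\otimes(L^{\boxtimes m}\boxtimes (L^\vee)^{\boxtimes m'})\big)$$
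a {\bf jump function} with kernel $\cF$. A {\bf jump set} is a Boolean combination of loci $\{J\ge j\}$ in $\mb(X,r)$. This covers the functions built from $L$ and fixed complexes by the six operations and nearby and vanishing cycles. Indeed, since $X$ is compact and $L$ is locally constant, each operation can be carried out on the kernel.

\begin{thrm}\label{thrmB}
Let $X$ be a smooth complex projective variety and $k$ any algebraically closed field. Let $C\subset X$ be a general complete intersection curve of large degree. Every irreducible component of the closure of a jump set in $\mb(X,r)$ restricts to a spectrally linear subvariety of $\cM(C,r)$.
\end{thrm}

For $H^1$ in rank one, the translated-subtorus property in any characteristic is due to Delzant \cite{Dz}.

\begin{cor}\label{corEven}
In every rank and characteristic, the irreducible components of the character variety of a smooth projective variety, and of its cohomology jump loci, have even dimension. The same holds for the closure of an absolute $\bC$-constructible set on any smooth variety, if its eigenvalues at infinity are roots of unity of bounded order.
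\end{cor}

These results do not decide whether absolute points are of geometric origin. For a single point, Theorem \ref{thrmA} only says that the determinant is torsion. Also, Theorem \ref{thrmB} does not treat open varieties, or truncations of complexes depending on $L$.

\subsection{Method}
Both theorems follow from an extension of the theorem of Bieri and Groves \cite{BG} to all ranks.

\begin{thrm}\label{thrmC}
Let $Z\subset\cM(C,r)$ be any irreducible closed subvariety.
\begin{enumerate}
\item $\Trop(Z)$ is closed, definable in $\bR_{\mathrm{an},\exp}$, and of pure real dimension $\dim Z$.
\item If $\Trop(Z)$ is $\bC^*$-invariant, then $Z$ is spectrally linear.
\end{enumerate}
\end{thrm}

We prove it in Sections \ref{secN}--\ref{secT}. In Section \ref{secA} we obtain the $\bC^*$-invariance for absolute sets from the WKB approximation, and the torsion from the Schneider-Lang theorem. In Section \ref{secR} we obtain it for jump sets, by building a non-archimedean substitute for the scaling of a Higgs field.

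Several ideas come from elsewhere. Limits of norms and their relation with WKB are from Parreau \cite{Pa} and Katzarkov-Noll-Pandit-Simpson \cite{KNPS}. That a whole character variety should look at infinity like a torus of local systems on a spectral curve is the picture of \cite{GMN,KoS}. Deducing algebraicity from linearity in periods follows Filip \cite{Fi}, and the transcendence step follows \cite{Si93,BK}. Section \ref{secR} is guided by the absence of holomorphic discs for a generic phase \cite{SV}, used by Kuwagaki \cite{Ku} to quantize smooth spectral curves.

\section{Families of norms}\label{secN}

This section contains the splitting lemma on which the local arguments rest.

\subsection{Notation}
Valuations $v$ are additive, real valued, and trivial on the prime field. The maximal ideal is $\fm$. A valued field is {\bf large} if it is algebraically closed and spherically complete, with value group $\bR$. Any two extensions of a valued field embed in a common large one. We use quantifier elimination and model completeness for algebraically closed non-trivially valued fields \cite[\S2.1]{HHM}.

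A {\bf norm} on a finite-dimensional vector space $V$ is a function of the form $\nu(\sum a_ie_i)=\min_i(v(a_i)+\nu(e_i))$ for some basis $e_i$, called orthogonal. The field will be large, local, or trivially valued. Then any two norms have a common orthogonal basis, and the norms form a complete metric space for $\sup|\nu-\nu'|$. Norms pass to subquotients, tensor products, and $\Hom$ spaces.

A family of norms $\nu_y$ is always assumed continuous in $y$. It is {\bf split} on a set if one basis is orthogonal at all points of the set. The functions $y\mapsto\nu_y(e_i)$ are then its {\bf exponents}. We write $V_{\ge\phi}$ and $V_{>\phi}$ for the sheaves of locally constant sections $w$ with $\nu(w)\ge\phi$, respectively $\nu(w)>\phi$, at every point.

\subsection{Splitting}

\begin{lemma}\label{lemSplit}
Let $\nu$ be a family on the unit ball of $\bR^n$, locally split with $C^1$ exponents outside a closed set $\Xi$ of Hausdorff codimension at least two. Let $\cC$ be a non-empty open cone and $m$ a $C^1$ function. Assume that for each exponent $\phi$, the form $d(\phi-m)$ is either positive on $\cC$ or negative on $\cC$.

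Then, on a concentric ball whose radius depends only on $\cC$, there is an orthogonal decomposition $V=V_+\oplus V_-$. Outside $\Xi$, the two summands are locally split with the two kinds of exponents. If $n=1$, this holds on every compact subinterval.
\end{lemma}

\begin{proof}
We may assume $m=0$. Group a local splitting as $V'_+\oplus V'_-$. For two overlapping splittings $V'_+\cap V''_-=0$, so $\dim V'_+$ is constant. Along a path avoiding $\Xi$ with velocity in $\cC$, the norm of a non-zero vector is locally a minimum of strictly monotone functions, so it has no interior local minimum. Hence it increases throughout if it increases near the end, and it decreases throughout if it decreases near the start.

Fix $y_\pm\in\pm\cC\setminus\Xi$ at distance about $1/2$ from the origin, close to one line through the origin. Let $V_\pm$ be the space $V'_\pm$ at $y_\pm$. For a dense set of $y$ near the origin, the broken segment $[y_-,y]\cup[y,y_+]$ is a path as above. On it the norms of the vectors of $V_+$ strictly increase, and those of $V_-$ strictly decrease. So $V=V_+\oplus V_-$. The norms of non-zero $w_\pm\in V_\pm$ agree at one point of the path at most. By continuity $\nu(w_++w_-)=\min\nu(w_\pm)$ near the origin.

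Take a local splitting at such a $y$, and $0\ne w\in V_+$ with component $w'$ in $V'_-$. If $w'\neq0$, then $\nu(w')-\nu(w)$ is non-negative and strictly decreasing along the path, hence positive at $y$. So the projection $V_+\to V'_+$ is an isometry at $y$, and at nearby points by continuity. The same holds for $V_-$. If $n=1$, take $y_\pm$ outside the subinterval.
\end{proof}

\subsection{Harmonic families}
A family on a complex manifold $U$ is {\bf harmonic} if it is locally Lipschitz and, outside a closed set of Hausdorff codimension at least two, locally split with exponents $\re f_j$, where the $f_j$ are holomorphic. The multiset $\{df_j\}$ is determined by the relative positions of nearby norms. So the coefficients of $\prod_j(T-df_j)$ are locally bounded holomorphic symmetric differentials, and extend to $U$. The roots form the {\bf spectral variety} $\Sigma\subset T^*U$, which is finite and open over $U$. Its tautological form is denoted $\lambda$.

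A family of this kind given only outside a proper analytic subset, with $df_j$ locally bounded on $U$, extends to $U$ by completeness.

\begin{cor}\label{corDec}
Near $x\in U$, a harmonic family is an orthogonal sum $\bigoplus_{p\in\Sigma_x}V_p$, where $V_p$ carries the exponents with $df_j$ near $p$. If $p\ne0$, there is a direction in which the norms of all non-zero vectors of $V_p$ strictly decrease. If $\Sigma$ is unramified over $x$, then $\nu_y=\nu_x+\re\int_x^y\lambda$ on $V_p$, so the family is split near $x$.
\end{cor}

\begin{proof}
Choose a direction on which the forms $\re p$ take distinct values, and apply Lemma \ref{lemSplit} repeatedly with $m$ linear. The other claims follow by integrating along generic segments.
\end{proof}

\section{The non-archimedean Hitchin map}\label{secH}

In this section $X$ is either the curve $C$, with local systems unipotent around $D$, or a connected smooth projective variety, with $\cA=\bigoplus_{i=1}^rH^0(X,S^i\Omega_X^1)$.

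\subsection{Two invariants}
A {\bf harmonic norm} on a local system $L$ over a valued field $K$ is a harmonic family on its stalks whose polynomial $\prod(T-df_j)$ is a point $b=h(L)$ of $\cA$. Near a puncture $|df_j|=O(|z|^{-1+1/r}|dz|)$, so the norm has a limit there in every sector.

Suppose $X=C$. Compare two decompositions as in Corollary \ref{corDec} near an unramified point. An off-diagonal block of the transition matrix has norm $\ge0$ nearby, and this norm strictly decreases in some direction. So it is $>0$. Hence the determinants of the diagonal blocks form a cocycle modulo $1+\fm$. Its monodromy is a homomorphism
$$\ab(L):H_1(\Sigma_b^\circ,\bZ)\to K^*/(1+\fm),\qquad v(\ab(L)(\gamma))=\re\int_\gamma\omega_b .$$
Here $\omega_b$ is the holomorphic form on $\Sigma_b$ which on each component is $\lambda$ times the multiplicity of that component. If $K\supset\bK$, let $\ini(L)(\gamma)$ be the residue of $t^{-\re\int_\gamma\omega_b}\ab(L)(\gamma)$.

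\begin{lemma}\label{lemUniq}
Up to extension of the field, $h(L)$ and $\ab(L)$ depend only on the semi-simplification of $L$, and not on the harmonic norm.
\end{lemma}

\begin{proof}
Let $L'\subset L$ be a sub-local system. Minus the norm of a flat generator of $\det L'$ is plurisubharmonic, and bounded near punctures. Its $dd^c$ is a positive current of class zero on a projective variety, so it vanishes. On a ball where $L$ is split, a Pl\"ucker coordinate of $L'$ which dominates at the center therefore dominates everywhere. So $L'$ is the graph of a map of norm $\ge0$ between complementary coordinate subspaces, and the splitting can be chosen compatible with $L'$. Thus $L'\oplus L/L'$ has a harmonic norm with the same invariants.

Now take two harmonic norms on $L$. By the maximum principle, each exterior power of the identity map between them has constant norm. Write this map in local splittings. An entry of least norm at the center has constant norm, again by the maximum principle, and so has least norm everywhere. Its row and column can be cleared by isometric changes of bases. By induction there is a common splitting, in which the exponents agree up to constants. Both invariants can be computed in it.
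\end{proof}

\subsection{Limits and existence}\label{subLim}
A {\bf trace polynomial} is a polynomial in the coefficients of the characteristic polynomials of the monodromy. These are all the regular functions on the moduli space \cite{Do}. Let $L_n$ be local systems over valued fields $K_n$, with $n$ running through a set with an ultrafilter. We write $L_n\to L$ if $v(F(L_n))\to v(F(L))$ for all trace polynomials $F$, with coefficients in a fixed ring mapping to all the fields.

\begin{prop}\label{propLim}
If $L_n\to L$ and each $L_n$ has a harmonic norm, then the semi-simplification of $L$ has one over some extension, and $h(L_n)\to h(L)$.
\end{prop}

\begin{proof}
Suppose first that $h(L_n)\to b$. Let $K_\infty$ be the valued field of sequences with valuations bounded below, modulo those whose valuations tend to $\infty$. The norms are locally uniformly Lipschitz, so the same construction on stalks gives a normed local system $L_\infty$ of rank $r$. We call it the {\bf ultralimit}.

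Near a point where the spectral variety of $b$ is unramified, Lemma \ref{lemSplit} gives decompositions $\bigoplus V_{n,p}$ on a neighborhood independent of $n$. On $V_{n,p}$ the norm is $\nu_x+\re\int_x\lambda+o(1)$. So the norm of $L_\infty$ is harmonic with invariant $b$. Over a common extension, $L_\infty$ and $L$ have the same characteristic polynomials, hence the same semi-simplification.

If $h(L_n)$ is unbounded, multiply the valuations by $\eps_n\to0$ so that the invariants converge to some $b\neq0$. The characteristic polynomials of the new ultralimit have integral coefficients. So its semi-simplification is bounded and has a constant harmonic norm. This contradicts Lemma \ref{lemUniq}.
\end{proof}

A {\bf curve point} of a $k$-variety is a $k((t))$-point lying on an algebraic curve, with any positive multiple of the $t$-adic valuation. By model completeness, every valued point is a limit of curve points. The coefficients of a curve point lie in a finitely generated ring $A\subset k$, and the point is a limit of its reductions modulo the maximal ideals of $A$. These reductions are points over fields $\mathbb{F}_q((t))$.

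Over such a field, an absolutely irreducible local system has a harmonic norm. Indeed, its monodromy fixes no point at infinity of the building of $PGL_r$, so an equivariant harmonic map exists \cite{GS,KSc}. This map is locally Lipschitz and, outside a closed set of Hausdorff codimension at least two, it is locally a pluriharmonic map to an apartment \cite[\S\S6--7]{GS}. Hodge theory handles the determinant. If $D\neq\emptyset$, the unipotent local monodromies have finite order, and one works on the compact orbifold $\bar C$.

Hence $h$ is defined at all valued points. Let $Z$ be a closed subvariety of the moduli space, and let $Z^{an}$ be the Berkovich space of $Z_\bK$.

\begin{cor}\label{corProper}
The map $h:Z^{an}\to\cA$ is continuous and proper. Its image $\Trop(Z)$ is closed.
\end{cor}

\begin{proof}
Continuity is Proposition \ref{propLim}. A bound on $h(L)$ bounds the Lipschitz constant of the norm, and hence bounds below the valuation of each trace polynomial.
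\end{proof}

\section{Tropicalization}\label{secT}

We now prove Theorem \ref{thrmC}. Put $d=\dim Z$ and $B=\Trop(Z)$.

\subsection{Definability}

\begin{prop}\label{propDef}
$B$ is definable in $\bR_{\mathrm{an},\exp}$.
\end{prop}

\begin{proof}
Fix a large field $K$ over which every point of $B$ is realized with a harmonic norm. Give its value group the structure $\bR_{\mathrm{an},\exp}$. Every definable subset of $K^m\times\bR^n$ is cut out by an $\bR_{\mathrm{an},\exp}$-condition on the real variables and on the valuations of finitely many polynomials. Indeed, such conditions are stable under a field quantifier $\exists z$, by quantifier elimination applied to the formula $\exists z\,\bigwedge_iv(F_i(y,z))=a_i$. So it suffices to define $B$ in this two-sorted structure.

Cut $\bar C$ into semialgebraic squares, with $D$ among the vertices. For a definable family of maps from the squares to the norms on $K^r$, it is a first order condition that a member glue to a harmonic norm with invariant $b$ on a local system in $Z$. So it suffices to put all harmonic norms on a square into one definable family.

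Let $\vec d(\nu_0,\nu_1)$ be the decreasing list of the numbers $\nu_1(e_i)-\nu_0(e_i)$, in a common orthogonal basis. Suppose that $\vec d(\nu_0,\nu)=\alpha$, $\vec d(\nu,\nu_1)=\alpha'$, and $\vec d(\nu_0,\nu_1)=\alpha+\alpha'$. We claim that this determines $\nu$. The sum of the first $j$ entries of $\vec d$ is the maximum of the difference of the two norms on $\Lambda^j$, and the sum of the last $j$ is the minimum. So $\nu-\nu_0$ equals $\sum_{i\le j}\alpha_i$ on $e_1\wedge\dots\wedge e_j$, and $\sum_{i>j}\alpha_i$ on $e_{j+1}\wedge\dots\wedge e_r$. Hence these two subspaces are orthogonal for $\nu$, for every $j$. The basis is therefore orthogonal for $\nu$, with $\nu(e_i)=\nu_0(e_i)+\alpha_i$.

Call an arc monotone if its interior avoids the branch points and punctures, and each difference $\re(\lambda_i-\lambda_j)$ of branches has constant sign on it, possibly zero. By Lemma \ref{lemSplit} and continuity, $\vec d$ between two points of such an arc is the list of the integrals of the $\re\lambda_j$, in a fixed order. By the claim, the norm on the arc is determined by its values at the ends.

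By cell decomposition, a dense subset of the square is a union of monotone horizontal segments whose ends lie on a bounded number of monotone arcs. All of these depend semialgebraically on $b$. The integrals are definable in $\bR_{\mathrm{an},\exp}$ by \cite{CLR}. So a harmonic norm is definably determined by $b$ and its values at a bounded number of points.
\end{proof}

\subsection{Periods}
Stratify $\cA$ by finitely many smooth algebraic strata on which the branch points, and the covers $\Sigma_b^\circ$ with their multiplicities, are topologically locally constant. On a stratum the $\Sigma_b$ form a smooth family. Locally there is a holomorphic period map $\pi(b)=[\omega_b]\in H^1(\Sigma_b,\bC)$.

\begin{lemma}\label{lemPer}
The differential of $\pi$ is injective, with values in $H^{1,0}$. Hence $\re\pi$ is an immersion.
\end{lemma}

\begin{proof}
The derivative is represented by the derivative $\dot\omega$ taken at a fixed point of $C$, and $\dot\omega\ne0$ if $\dot b\neq0$. Near a point of $\Sigma_b\setminus\Sigma_b^\circ$, write the projection as $z=z_0(b)+w^e$, and let $f(w,b)$ be a primitive of $\omega_b$. Then $\dot\omega=d(\partial_bf-\dot z_0\,df/dz)$. Over $C$ the function $df/dz$ is holomorphic, and over $D$ we have $\dot z_0=0$. So $\dot\omega$ is holomorphic.
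\end{proof}

Let $B'$ be the set of points of $B$ having a neighborhood in $B$ inside one stratum. It is open and dense in $B$.

\begin{lemma}\label{lemUnit}
Let $x\in Z^{an}$ with $b=h(x)\in B'$, and let $\gamma\in H_1(\Sigma_b^\circ,\bZ)$. There are a rational function $F$ invertible at $x$, and a power $N$ of the characteristic exponent of $k$, such that $\ab(x')(\gamma)^N=F(x')$ modulo $1+\fm$ for all $x'$ near $x$.
\end{lemma}

\begin{proof}
The element $\ini(x)(\gamma)$ lies in the residue field of an extension $K'$ of the completed field $\mathcal H(x)$. By Lemma \ref{lemUniq}, any two embeddings of $K'$ over $\mathcal H(x)$ into a valued field agree on it. So it is purely inseparable over the residue field of $\mathcal H(x)$. This gives $F$ and $N$ satisfying the equality at $x$.

Let $x_n\to x$ along an ultrafilter. Since $h(x_n)$ lies in the stratum of $b$, the decompositions in the proof of Proposition \ref{propLim} compute $\ab(x_n)(\gamma)$ as a finite product $u_n$ of determinants. The sequence $(u_n)$ represents $\ab(x)(\gamma)$ in $K_\infty$. So $v(u_n^N/F(x_n)-1)$ has a positive limit, and is positive for almost all $n$.
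\end{proof}

The first paragraph is valid for all $b$. It shows that $\ini(L)$ has values in $k^*$ if $L\in Z(\bK)$.

We also need the following remark. Let $F_1,\dots,F_n$ have valuation zero at $x$, with residues $\tilde F_i$. Let $w$ be a $\bQ$-valued valuation of the residue field, trivial on $k$. Then:
\begin{itemize}
\item[$(*)$] every neighborhood of $x$ contains a point where $(v(F_i))_i$ is a positive multiple of $(w(\tilde F_i))_i$.
\end{itemize}
Indeed, these are first order conditions. They hold for the composite of the valuations $x$ and $w$, hence at some $\bK$-point by model completeness.

\begin{prop}\label{propPoly}
Let $b\in B'$. Near $b$, the map $\re\pi$ identifies $B$ with a finite union of polyhedra with rational slopes, of dimension $d$ at $b$. Every non-empty open and closed subset $E$ of $h^{-1}(b)$ contains a point $x$ where the values of $\ini(x)$ generate a field of transcendence degree $d$ over $k$.
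\end{prop}

\begin{proof}
By Corollary \ref{corProper} and Lemma \ref{lemUnit}, the preimage of a neighborhood of $b$ is covered by finitely many affinoid domains on which $\re\pi\circ h$ is a multiple of the valuation of a tuple of units. Their images are finite unions of polyhedra with rational slopes, of dimension at most $d$ \cite{BG}.

Since $\re\pi$ is locally injective, $E$ is a finite union of affinoid domains. Each has a finite Shilov boundary, consisting of points with residue field of transcendence degree $d$ \cite[2.4.4]{Be}. Choose a minimal set of such points on which every regular function on $Z_\bK$ attains its least valuation on $E$. Let $x$ be one of them. By minimality, some regular $G_0$ has valuation zero at $x$ and positive valuation at the others. If $G$ is regular with valuation zero at $x$, then $v(G_0^nG)\ge0$ on $E$ for $n\gg0$. So the residue field at $x$ is generated by residues of functions with $v\ge0$ on $E$.

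Suppose that one such residue $\tilde G$ is transcendental over the field generated by the values of $\ini(x)$. Take $w$ trivial on that field and negative on $\tilde G$. By $(*)$ there is a point near $x$ with the same real periods, hence in $E$, where $v(G)<0$. This contradiction proves the last claim.

Finally, apply $(*)$ to $d$ algebraically independent values of $\ini(x)$. A projection of the polyhedral germ to $\bR^d$ then contains every rational direction, so the germ has dimension $d$.
\end{proof}

This proves Theorem \ref{thrmC} (1).

\subsection{Proof of Theorem \ref{thrmC} (2)}\label{subCrit}
Assume that $B$ is $\bC^*$-invariant. Near the points of a dense open subset of $B'$, the set $\re\pi(B)$ is open in a $d$-dimensional affine subspace $H$ with rational direction. We have $\pi(\zeta b)=\zeta\pi(b)$ for $\zeta$ near $1$. So $H$ is a linear subspace and $\pi(B)\subset H_\bC$. By Lemma \ref{lemPer}, $B$ equals $\pi^{-1}(H_\bC)$ near such a point. It is thus a complex manifold there, of dimension $d/2$. Its tangent space gives $d/2$ independent holomorphic forms in $H_\bC$. Hence $H$ is a rational Hodge substructure. It equals $H^1(Q_b,\bR)$ for a quotient $Q_b$ of the Jacobian by an abelian subvariety, and $\omega_b$ comes from $Q_b$.

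The pairs $(b,Q)$, with $Q$ such a quotient of dimension $d/2$ from which $\omega_b$ comes, are parametrized by countably many algebraic varieties. By Lemma \ref{lemPer}, their images in $\cA$ have dimension at most $d/2$. The locus where $B$ is a complex manifold is dense and definable, so it has finitely many connected components. By Baire's theorem and analytic continuation, each lies in the closure of one of these images. So the Zariski closure $\bar B$ has pure dimension $d/2$.

Let $B^\circ$ be the set of smooth points of $\bar B$ having a neighborhood in $\bar B$ inside one stratum. It is Zariski open and dense. By analytic continuation, $H$ and $Q_b$ extend over $B^\circ$, and $\re\pi$ is a local diffeomorphism from $B^\circ$ to $H$. The set $B\cap B^\circ$ is closed and locally polyhedral in $B^\circ$, and has interior points in every component.

If $B\cap B^\circ\neq B^\circ$, its boundary contains a face of real codimension one. This face is locally $\bC^*$-invariant, so as above its complex periods lie in a hyperplane of $H_\bC$. It then lies in a proper complex analytic subset of $B^\circ$, which is impossible. Hence $B=\bar B$, and condition (1) of Definition \ref{defLin} holds.

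Let $b\in B^\circ$, and let $N_b\subset H_1(\Sigma_b^\circ,\bZ)$ be the annihilator of $H$. For $\gamma\in N_b$, the function $F$ of Lemma \ref{lemUnit} has valuation zero on a whole neighborhood of $x$. By $(*)$ its residue lies in $k$. Therefore
$$\tau(x):=\ab(x)|_{N_b}\in\Hom(N_b,k^*)$$
is locally constant on $h^{-1}(B^\circ)$. It takes finitely many values on the compact set $h^{-1}(b)$. Each value defines a translate of the $d$-dimensional torus of characters trivial on $N_b$, and $\ini_bZ$ lies in the union of these translates. By Proposition \ref{propPoly}, the generic point of each translate is of the form $\ini(x)$. By Lemma \ref{lemUnit} and model completeness, the $\bK$-points of $h^{-1}(b)$ near $x$ have Zariski dense image in the translate. This is condition (2). \qed

\section{Absolute sets}\label{secA}

We now prove Theorem \ref{thrmA}. Here $k=\bC$, and $Z$ is a component of the closure of $f^*S$.

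\subsection{The de Rham side}
Let $\cM_{\rm Hod}$ be the moduli space of semistable logarithmic $\hbar$-connections on $(\bar C,D)$ of rank $r$ and degree zero, with nilpotent residues. It is a good quotient of a variety $R$ carrying a universal family \cite{Si94}. We use three known facts.
\begin{itemize}
\item The fiber $\cM_{\rm DR}$ over $\hbar=1$ is analytically isomorphic to $\cM(C,r)$ \cite[\S1.4]{BBT}.
\item The quotient by $\bC^*$ of the complement of the nilpotent Higgs bundles in $\cM_{\rm Hod}$ is compact. See \cite[\S11]{Si97}; the existence of limits needed there is in \cite{Lan} for the logarithmic case.
\item A convergent sequence in a good quotient has a subsequence which lifts to a convergent sequence.
\end{itemize}

The set $f^*S$ is absolute. By \cite[Proposition 7.4.6]{BW}, if all Galois conjugates of a subset of a variety are analytically constructible, then the closures of its components are algebraic. Hence $Z$ corresponds to an algebraic subvariety $Z_{\rm DR}\subset\cM_{\rm DR}$. Moreover $Z^\sigma$ is a component of the closure of $(f^*S)^\sigma$. In case (2), every $Z^\sigma$ is thus defined over $\bar\bQ$.

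Let $\cZ\subset R$ be the closure of the preimage of $\bC^*\cdot Z_{\rm DR}$. Let $\cZ_0$ and $\cZ_+$ be the subsets where $\hbar=0$ and $\hbar>0$. Every point of $\cZ_0$ is a limit of points of $\cZ_+$.

\subsection{The WKB approximation}
Fix $z_0=(E,\theta)\in\cZ_0$, with characteristic polynomial $b$. Let $C^\circ\subset C$ be an affine open set avoiding the branch points, and shrink $\Sigma_b^\circ$ accordingly. Over $C^\circ$ times an affine neighborhood of $z_0$, choose an algebraic relative connection $\nabla^0$ on the universal bundle. Write the universal $\hbar$-connection as
$$\hbar\nabla=\hbar\nabla^0+\Theta .$$
For $p\in\Sigma_b^\circ$, let $e_p$ be the spectral projector of $\Theta$ for the eigenvalues near $p$. For a cycle $\gamma$ in $\Sigma_b^\circ$ and $z\in\cZ_+$ near $z_0$, let $u_\gamma(z)$ be the holonomy along $\gamma$ of the rank one connection $\det(e_p\nabla e_p)$. It is continuous in $z$.

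Let $z_n\to z_0$ in $\cZ_+$. Form the ultralimit $L_\infty$ of the local systems of flat sections, using $-\hbar_n\log|\cdot|$ on $\bC$ and $-\hbar_n\log\|\cdot\|$ for a Hermitian metric on the universal bundle. It is a valued point of $Z$.

\begin{lemma}\label{lemWKB}
The norm of $L_\infty$ is harmonic, and $h(L_\infty)=b$. The class $\ab(L_\infty)(\gamma)$ is represented by a sequence $(1+o(1))u_\gamma(z_n)$.
\end{lemma}

\begin{proof}
Work near $x\in C^\circ$, in frames adapted to the $e_p$. Flat sections satisfy $\hbar\,ds=-(\Theta+O(\hbar))s$, with $\Theta$ block diagonal. Choose a direction separating the forms $\re p$, and a metric in which the nilpotent part of $\theta$ is small near $x$. Divide the blocks into those growing faster and slower than a given rate. Along paths close to the chosen direction, the ratio $\rho$ of the slow to the fast component satisfies
$$\hbar\dot\rho\le-c\rho+O(\hbar)(1+\rho^2),\qquad c>0.$$
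So the solutions which are purely fast at a point $y_-$ before $x$ stay within angle $O(\hbar)$ of the fast blocks near $x$. The same holds backwards for the solutions which are purely slow at a point $y_+$ after $x$. Intersecting the two resulting flags gives flat subspaces $V_{n,p}$ within angle $O(\hbar)$ of the image of $e_p$, on a fixed neighborhood of $x$.

Their angles are bounded below, so they are orthogonal in the limit. The limit norm does not depend on the metric, and the nilpotent part of $\theta$ can be made arbitrarily small near any point. So on the $p$-th summand the limit norm has differential $\re\lambda$. This proves the first claim.

The off-diagonal blocks of $\nabla$ are $O(1)$. Hence the projection by $e_p$ of a flat generator of $\det V_{n,p}$ is flat for $\det(e_p\nabla e_p)$ up to a relative error $O(\hbar)$. On overlaps, these projections respect the diagonal transition determinants up to factors $1+O(\hbar)$. This proves the second claim.
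\end{proof}

\subsection{Proof of Theorem \ref{thrmA} (1)}\label{subA1}
Let $B_{\rm DR}\subset\cA$ be the set of characteristic polynomials of the points of $\cZ_0$. It is constructible and $\bC^*$-invariant. By Lemma \ref{lemWKB}, it is contained in $\Trop(Z)$.

Conversely, let $L$ be a curve point of $Z$ with $h(L)\neq0$. Its values at $t=e^{-n}$ leave every compact set. After passing to a subsequence and multiplying the connections by suitable $\hbar_n\to0^+$, they lift to points $z_n\in\cZ_+$ converging to a non-nilpotent $z_0\in\cZ_0$. The valuations of trace polynomials at $L_\infty$ are $\lim n\hbar_n$ times their $t$-adic orders. This limit is finite because the valuations are, and it is positive because $h(L_\infty)\ne0$. After rescaling the $\hbar_n$ by a constant, $L_\infty$ and $L$ define the same valuation. So $h(L)\in B_{\rm DR}$.

Curve points are dense, so $\Trop(Z)$ is the closure of $B_{\rm DR}$. Theorem \ref{thrmC} applies. \qed

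\medskip
This description shows that $\Trop(Z)$ and $B^\circ$ are compatible with conjugation by $\sigma$. So is $Q_b$, whose holomorphic forms are the derivatives $\dot\omega$ along $B^\circ$.

\subsection{Proof of Theorem \ref{thrmA} (2)}
The rank one connections produced by WKB may be irregular, so we need a variant of the usual transcendence argument.

\begin{lemma}\label{lemSL}
Let $\nabla$ be an algebraic rank one connection on a smooth affine curve $U$, and $G$ a semi-abelian subvariety of the Albanese variety of $U$. Suppose that for every $\sigma\in{\rm Aut}(\bC/\bar\bQ)$ the holonomy of $\nabla^\sigma$ is algebraic on $H_1(G^\sigma,\bZ)$. Then the holonomy of $\nabla$ has finite order on $H_1(G,\bZ)$.
\end{lemma}

\begin{proof}
Write $\nabla=\nabla'+\alpha$, where $\nabla'$ is a connection on the complete curve and $\alpha$ is an algebraic form on $U$. Let $G^\natural$ be the universal vector extension, so that $\Lie G^\natural=H_1(G,\bC)$ \cite[\S10.1]{De}. The connection $\nabla'$ gives an extension of the Jacobian by $\mathbb G_m$, with a splitting of Lie algebras. Pull it back to an extension $\tilde G$ of $G^\natural$, and modify the splitting by the de Rham class of $\alpha$. We obtain a subspace $W\subset\Lie\tilde G$ isomorphic to $\Lie G^\natural$. The exponential of the lift of $\gamma\in H_1(G,\bZ)$ to $W$ is the holonomy of $\nabla$ along $\gamma$. The construction commutes with $\sigma$.

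Spread out these data over a smooth irreducible $\bar\bQ$-variety. The holonomies are locally holomorphic functions of the parameter, with algebraic values at all $\bar\bQ$-generic points. So they are constant, and we may specialize to data defined over $\bar\bQ$.

The Schneider-Lang theorem says that a $\bar\bQ$-subspace of the Lie algebra of a commutative algebraic group is the Lie algebra of an algebraic subgroup, if it is spanned over $\bC$ by logarithms of algebraic points \cite[Th\'eor\`eme 5.2.1]{Wa}. It applies to $W$. The resulting subgroup contains the holonomies and meets $\mathbb G_m$ in a finite group.
\end{proof}

If $Z$ is a point $L$, then $\ini_0Z=\{\det L\}$ and the lemma applies directly. Otherwise fix $0\ne b\in B^\circ$ and a value $\tau\in\Hom(N_b,\bC^*)$ as in \ref{subCrit}. We must show that $\tau$ is torsion. Applying \ref{subCrit} with $k=\bar\bQ$ shows that all such values are algebraic, for $Z$ and for every $Z^\sigma$.

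Since $\tau(x)$ is locally constant, we may move $b$ slightly and assume that $\tau$ is attained at a curve point. By \ref{subA1} and Lemma \ref{lemWKB}, there is a sequence $z_n\to z_0$ in $\cZ_+$ with $u_\gamma(z_n)\to\tau(\gamma)$ for $\gamma\in N_b$. By the same lemma, every limit of $(u_\gamma)_{\gamma\in N_b}$ at $z_0$ along $\cZ_+$ is one of the finitely many values of $\tau(x)$ on $h^{-1}(b)$. So the limit is unique on each local connected component of the semialgebraic set $\cZ_+$. By curve selection, $\tau$ is the limit as $q\to0^+$ along an algebraic arc $z(q)$ with $\hbar=q^N$.

The Taylor coefficients in $q$ of the projectors $e_p$ are algebraic on the affine curve $\Sigma_b^\circ$. Trivialize the deformation of the determinant line bundle to finite order. Then
$$\det(e_p\nabla e_p)=\nabla_0+\sum_{j=1}^Nq^{-j}\alpha_j+O(q),$$
with $\nabla_0$ an algebraic connection and the $\alpha_j$ algebraic forms. Hence
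$$u_\gamma(z(q))=(1+O(q))\,{\rm hol}_{\nabla_0}(\gamma)\exp\Big(-\sum_jq^{-j}\int_\gamma\alpha_j\Big).$$
For $\gamma\in N_b$ this has finitely many limit points, all in $\bC^*$. So the integrals vanish, and $\tau$ is the holonomy of $\nabla_0$ on $N_b$.

The same argument applies to the conjugate of the arc by $\sigma$. It shows that the holonomy of $\nabla_0^\sigma$ on $N_{b^\sigma}$ is one of the values attached to $Z^\sigma$, so it is algebraic. Now $N_b=H_1(G,\bZ)$, where $G$ is the kernel of the map from the Albanese variety of $\Sigma_b^\circ$ to $Q_b$. By Lemma \ref{lemSL}, $\tau$ is torsion. \qed

\section{Scaling the spectral variety}\label{secR}

This section proves Theorem \ref{thrmB}. Throughout, $X$ is smooth and projective. Until \ref{subB}, the field $k$ is finite and $K=k((t))$.

\subsection{Statement}

\begin{thrm}\label{thrmRot}
Let $L$ be a $K$-local system with a harmonic norm. Fix finitely many jump functions with kernels over $k$. For a dense set of $\zeta\in\bC^*$ there are local systems $L_0$ and $L'$ over valued extensions of $K$ such that:
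\begin{enumerate}
\item the given jump functions take the same values at $L_0$ and at $L$;
\item the same trace polynomials over $K$ vanish at $L_0$ and at $L'$, and they vanish at $L$;
\item $h(L')=\zeta\cdot h(L)$.
\end{enumerate}
\end{thrm}

We first scale the spectral variety locally, and glue the results approximately. We then remove the errors by successive corrections. Proposition \ref{propComp} shows that the obstructions vanish.

\subsection{Local theory}
Give $k$ the trivial valuation, and put $\bS=\bC\setminus\bR_{\le0}$. Let $f$ be a multivalued function on a ball $U$, whose branches $f_j$ are the roots of a monic polynomial with holomorphic coefficients and have bounded differentials. Consider a family $\mu_{y,\zeta}$ of norms on a $k$-vector space $W$, over an open subset of $U\times\bS$. It is {\bf exact for $f$} if it is positively homogeneous in $\zeta$ and, for $y$ outside a proper analytic subset, locally split with exponents of the form $\re(\zeta f_j)$.

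\begin{lemma}\label{lemRot}
Assume that all branches of $f$ vanish at $x\in U$.
\begin{enumerate}
\item A harmonic family on $W$ with exponents $\re f_j$ extends, after shrinking $U$, to an exact family on $U\times\bS$.
\item For an exact family near $(x,\zeta_0)$, there is a neighborhood of $\zeta_0$ with the following property. If $\mu_{y,\zeta}(w)\ge0$ for one $\zeta$ in it and all $y$ near $x$, then this holds for all $\zeta$ in it and all $y$ in one neighborhood of $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ run through the differences of the functions $0,f_j$ which are not identically zero. Choose a modification of $U$ with a normal crossings divisor $E$, such that the fiber over $x$ is a union of components of $E$. We require that off $E$ the modification is an isomorphism, $f$ is unramified, no $F$ vanishes, and the family is locally split.

Near a point over $x$, let $E=\{z_1\cdots z_l=0\}$. Each $F$ is a unit times a monomial $z^m$, with $0\neq m\in\bQ_{\ge0}^l$. In the coordinates $\log z_1,\dots,\log z_l,z_{l+1},\dots$, the function $\log F$ has bounded first and second derivatives. Its derivative along $e=\sum_{i\le l}z_i\partial_{z_i}$ is close to $\sum m_i>0$. So, at each point and for each $\theta$, we can choose a unit complex multiple of $e$ on which all the forms $d\re(e^{i\theta}F)/|F|$ are bounded away from zero, uniformly.

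Measure balls with a Hermitian metric on the logarithmic tangent bundle. By Lemma \ref{lemSplit} there are $\eps,\eta>0$ such that, for all $\theta$ and all $y\notin E$ close enough to the fiber over $x$:
\begin{itemize}
\item[(a)] A family with exponents $\re(e^{i\theta}f_j)$ is split on $B(y,2\eps)$. An exact family is split on $B(y,2\eps)\times\{|\arg\zeta-\theta|<\eta\}$.
\item[(b)] If $\re(e^{i\theta}F)\ge0$ on $B(y,\eps)$, then $\re(e^{i\theta'}F(y))\ge0$ for $|\theta'-\theta|<\eta$.
\end{itemize}
Here (b) holds because $\arg F$ takes on $B(y,\eps)$ all values within $\eta$ of $\arg F(y)$. These balls shrink to $x$ in $U$ as $y\to x$. Part (2) follows by expanding $w$ in a splitting as in (a), and applying (b).

For (1), suppose the family is known at the angle $\theta$. For $|\theta'-\theta|<\eta$, define the norm at $(y,e^{i\theta'})$ by taking a splitting on $B(y,\eps)$ and replacing its exponents by $\re(e^{i\theta'}f_j(y))$. A non-zero entry of the transition matrix between two such splittings forces an inequality as in (b). So the definition is independent of the choice.

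A splitting on $B(y,2\eps)$ serves for all points of $B(y,\eps)$. So the new family is locally split, and it extends over the image of $E$. For the same reason, repeating the construction from the angle $\theta\pm\eta/2$ gives the same norms on the overlap. Finitely many steps cover $[-\pi,\pi]$.
\end{proof}

For an exact family on $U\times\bS$, and for $z\in\bC$ and $a\in\bR$, consider the sheaves
$$\cG_z=W_{\ge\re(\zeta z)}/W_{>\re(\zeta z)}\ \text{ on }U\times\bS,\qquad \cG^1_a=W_{\ge a}/W_{>a}\ \text{ on }U,$$
the second one for the family $\mu_{\cdot,1}$.

\begin{lemma}\label{lemGr}
The sheaf $\cG_z$ is a pullback from $U$. It vanishes over $x$ unless $(z,0)$ is a limit of $(f_j,df_j)$ at $x$. Restriction to $\zeta=1$ gives an isomorphism $\bigoplus_{\re z=a}\cG_z|_{\zeta=1}\simeq\cG_a^1$.
\end{lemma}

\begin{proof}
Apply Corollary \ref{corDec} at $(x,\zeta_0)$. It gives $W=\bigoplus W_{z',\xi}$, indexed by the limits $(z',\xi)$ of $(f_j,df_j)$ at $x$. Over $x$, the non-zero vectors of $W_{z',\xi}$ have norm $\re(\zeta z')$. A summand with $\xi\ne0$ contributes to neither stalk, since its norms decrease in some direction of $U$. A summand with $z'\neq z$ does not contribute to $\cG_z$, as one sees by varying $\zeta$.

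The contribution of $W_{z,0}$ consists of the vectors of norm $\ge\re(\zeta z)$ near the point. By Lemma \ref{lemRot} (2), it is locally independent of $\zeta$, and it is the same whether or not $\zeta$ is allowed to vary. This gives the last two claims. The first follows by \cite[2.7.8]{KS}.
\end{proof}

Near each point $p$ of a spectral variety $\Sigma$, the form $\lambda$ has a continuous primitive. Indeed, on a resolution $\Sigma'\to\Sigma$ it is closed and vanishes on the fibers. So it has a primitive near the fiber over $p$, equal to zero on that fiber. The two pullbacks of this primitive to $\Sigma'\times_\Sigma\Sigma'$ differ by a locally constant function, hence agree near the fiber.

A {\bf piece} $(P,f)$ over $U$ is a connected component $P$ of $\Sigma|_U$ together with a primitive $f$. For $c\in\bC\setminus\bR$ and $s\in\bR$ we put
$$\zeta_s=1+sc,\qquad\beta(z)=\re(cz).$$
Note that $|\zeta_s|$ is bounded below by a positive number.

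\begin{lemma}\label{lemSS}
Let $W$ be exact for a piece $(P,f)$. Let $\mathcal W$ be the sheaf on $U\times\bR_s\times\bR_a$ with stalks $\{w\mid\mu_{x,\zeta_s}(w)>a\}$. Every non-zero covector of its microsupport is a real multiple of
$$\re(\zeta_sp)+\beta(f(p))\,ds-da$$
for some $p\in P$ over $x$ with $a=\re(\zeta_sf(p))$. The analogous statement holds with $s=0$ fixed.
\end{lemma}

\begin{proof}
This is clear where the family is split. The family is locally Lipschitz, so the stalks increase along a cone around $-\partial_a$. By \cite[5.2.3]{KS}, the covectors of $SS(\mathcal W)$ are locally bounded by a multiple of their $da$-component.

Suppose that there are covectors not on the list. Let $\Xi\subsetneq U$ be the smallest analytic subset over which they lie. One of them lies over a smooth point of $\Xi$. Its translates by the conormal space of $\Xi$ form an affine space of real dimension at least two, with only finitely many points on the list. The complement of these points is connected. By involutivity \cite[6.5.2, 6.5.4]{KS}, it lies in $SS(\mathcal W)$. This contradicts the bound.
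\end{proof}

\subsection{First approximation}
Let $\Sigma$ be the spectral variety of $L$. We claim that near each $x\in X$ there is an orthogonal decomposition
$$L=\bigoplus_jW_j\otimes_kK,\qquad\nu=a_j+\mu\ \text{ on }W_j,$$
where $a_j\in\bR$ and $\mu$ has as exponents branches of $\re f_j$, for a piece $(P_j,f_j)$ with $f_j=0$ over $x$.

Indeed, take a basis of each $V_p$ orthogonal for $\nu_x$, with norms in $[0,1)$. Let the $W_j$ be the $k$-spans of the basis vectors of equal norm $a_j$. The values of $\nu_x$ are discrete. So for $y$ near $x$, the number $\nu_y(w)$ depends only on the leading term of $w$ for $\nu_x$, and $\nu_x(w)$ is obtained from it by rounding. This gives the decomposition. It also shows that the leading terms of a local splitting of $V_p$ split the $W_j$. The exponents differ from $a_j+\re f_j$ by locally constant functions on the unramified part of $P_j$. These vanish by continuity at $x$.

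Extend each $\mu$ by Lemma \ref{lemRot}. Cover $X$ by finitely many small convex balls $U_i$ with such decompositions $L|_{U_i}=V_i$. Let $\Gamma\subset\bC$ be a finitely generated group containing the values of all $f_j-f_{j'}$ on $P_j\cap P_{j'}$. Choose $c$ such that $\beta$ is injective on $\Gamma$. This excludes countably many real lines.

Give $K[\Gamma]$ the valuations $v_s(\sum u_\gamma[\gamma])=\min(v(u_\gamma)+s\beta(\gamma))$. Let $\epsilon:K[\Gamma]\to K$ send each $[\gamma]$ to $1$. Using $a_j+\mu_{x,\zeta_s}$ on $W_j$, we get norms on $V_i[\Gamma]$ parametrized by $U_i\times\bR$. The exponents of the summand $W_jt^n[\gamma]$ are $a+\re(\zeta_sf)$, where
$$(a,P,f)=(a_j+n-\re\gamma,\ P_j,\ f_j+\gamma).$$
We call this triple its {\bf label}. Two labels are compatible if they have the same $a$ and their primitives agree at some common point of their pieces. A map is {\bf homogeneous} if it has non-zero components only between compatible labels.

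\begin{prop}\label{propFirst}
After shrinking the $U_i$, there are $\delta>0$ and homogeneous sections $\bar g_{ii'}$ of
$$\Hom(V_{i'},V_i)[\Gamma]_{\ge0}\,/\,\Hom(V_{i'},V_i)[\Gamma]_{>\delta}$$
over $(U_i\cap U_{i'})\times\bR$ which form a cocycle. At $s=0$, $\epsilon(\bar g)$ is the class of the cocycle of $L$.
\end{prop}

\begin{proof}
A transition map of $L$ is a sum of terms $t^ng$ with $g\in\Hom(W_{j'},W_j)$. This space is exact for $f_j-f_{j'}$, and $g$ gives a section of $\cG^1_a$ with $a=a_{j'}-a_j-n$. By Lemma \ref{lemGr}, it lifts uniquely to a sum of sections $g_z$ of the $\cG_z$ with $\re z=a$. Moreover $g_z=0$ unless $z$ is a value of $f_j-f_{j'}$ on $P_j\cap P_{j'}$. The sum of the terms $t^ng_z[-z]$ is therefore homogeneous. By uniqueness, these sums form a cocycle modulo sections of positive norm.

The directions of the $\zeta_s$ lie in a compact arc of $\bS$. Over this arc and compact subsets of the overlaps, the sections and their relations lift to the quotient by the sections of norm $>\delta'$, for some $\delta'>0$. The result follows by homogeneity in $\zeta$, with $\delta=\delta'\min|\zeta_s|$.
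\end{proof}

Duals and external tensor products of these data are data of the same kind on powers of $X$, with the same $\Gamma$ and the same parameter $s$.

\subsection{Comparison of cohomology}
Put $Y=X\times\bR$. Let $\mathsf E\subset\bR$ be the countable $\bQ$-span of $1$, the $a_j$, and $\re\Gamma$. Take $\alpha<\alpha'\le\alpha+\delta$ outside $\mathsf E$. The sheaves $V_i[\Gamma]_{>\alpha}/V_i[\Gamma]_{>\alpha'}$ glue to a sheaf $\cB$ on $Y$, which we call a {\bf band}. Let $\cB^0=L_{>\alpha}/L_{>\alpha'}$.

For finite $\Phi\subset\Gamma$, let $\cB^\Phi\subset\cB$ be generated by the sections which, in some chart, involve only the $[\gamma]$ with $\gamma\in\Phi$. Put
$$H_b^*(Y,\cF\otimes\cB)=\varinjlim_\Phi H^*(Y,\cF\otimes\cB^\Phi).$$

\begin{prop}\label{propComp}
Let $\cF\in D^b_c(X,k)$. If the $U_i$ are chosen small enough, and then $\Gamma$ large enough, restriction to $s=0$ followed by $\epsilon$ is an isomorphism
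$$H_b^*(Y,\cF\otimes\cB)\simeq H^*(X,\cF\otimes\cB^0)$$
for all bands. The same holds for tensor constructions on powers of $X$.
\end{prop}

\begin{proof}
The proof for tensor constructions is identical. By subdividing, we may assume that $\eta=\alpha'-\alpha$ is as small as we like.

\smallskip
{\it Step 1: weights.} Let $\Lambda$ be the union of $SS(\cF)$ and the zero section. It is a $\bC^*$-invariant Lagrangian subvariety of the holomorphic cotangent bundle, so $\lambda$ vanishes on it. Call the points of $\Sigma\cap\Lambda$ critical. On a neighborhood $N_0$ of the critical set in $\Sigma$, the form $\lambda$ has a primitive $F_0$ vanishing on that set.

Choose a finite partition of unity $\chi_0,\chi_1,\dots$ on $\Sigma$ by functions which are locally pullbacks of smooth functions on $X$. We require that $\chi_0=1$ near the critical set, and that $\chi_e$ be supported in an open set $N_e$ on which $\lambda$ has a primitive $F_e$. Take the $U_i$ so small that each $\chi_e$ is a pullback on each piece, and that a piece meeting its support lies in $N_e$. Let $\Gamma$ contain the resulting constants $f_j-F_e$.

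A weight assigns to each label over $U_i$ a smooth function $U_i\to[0,1]$, such that compatible labels get the same function on the overlap. Let $\chi_{e,\gamma}$ assign $\chi_e|_P$ to $(a,P,f)$ if $f=F_e+\gamma$, and $0$ otherwise. This is a weight, since the intersection of two pieces is empty or surjects onto the overlap. Put $\chi_\Phi=\sum_e\sum_{\gamma\in\Phi}\chi_{e,\gamma}$. These weights have derivatives bounded independently of $\Phi$. Near each critical point they are identically $0$ or $1$.

For a weight $\chi$, let $\cB[\chi]\subset\cB$ be given on each summand by $W_{>\alpha'-\eta\chi}/W_{>\alpha'}$. By homogeneity this is well defined. The systems $\cB[\chi_\Phi]$ and $\cB^\Phi$ are cofinal. So it suffices to show that for $\Phi\ni0$ the three maps
\begin{equation}\label{eqThree}
\cB[\chi_{0,0}]\to\cB[\chi_\Phi],\qquad\cB[\chi_{0,0}]\to\cB^0[\chi_0],\qquad\cB^0[\chi_0]\to\cB^0
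\end{equation}
induce isomorphisms on cohomology after tensoring with $\cF$. The sheaves on $Y$ are locally finite direct sums over the first entry $a\in\mathsf E$ of the label, so we may fix $a$ when studying them. Finitely many labels then remain.

\smallskip
{\it Step 2: the first map.} Let $\chi^u$, for $u\in\bR$, be a smooth path of convex combinations going from $\chi_{0,0}$ to $\chi_\Phi$. Consider the sheaf $\mathcal Q=\cB[\chi^u]/\cB[\chi_{0,0}]$ on $X\times\bR_s\times\bR_u$. It is locally built from pullbacks of the sheaves of Lemma \ref{lemSS}. The covectors listed there pull back to multiples of
$$\xi=\re(\zeta_sp)+\beta(f(p))\,ds+\eta\,d\chi,\quad\text{where }\ a+\re(\zeta_sf(p))=\alpha'-\eta\chi,$$
and $\chi$ is $\chi^u$ or $\chi_{0,0}$. There are three cases.
\begin{itemize}
\item $p$ is not critical. Then $d\chi=0$, or $p$ lies in a fixed compact set disjoint from $\Lambda$. For $\eta$ small, the $X$-component of $\xi$ is not in $\Lambda$.
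\item $p$ is critical and $f(p)=0$. The equation reads $a=\alpha$, which is impossible.
\item $p$ is critical and $f(p)\in\Gamma\setminus\{0\}$. Then the $ds$-component $\beta(f(p))$ is non-zero, and the equation bounds $s$.
\end{itemize}
So the pullbacks and the tensor product with $\cF$ are non-characteristic \cite[5.4.13, 5.4.14]{KS}. Let $\mathcal R$ be the direct image of $\cF\otimes\mathcal Q$ on the $(s,u)$-plane. By \cite[5.4.4]{KS}, only the third case contributes to $SS(\mathcal R)$. Its non-zero covectors have non-zero $ds$-component and lie over $|s|<s_0$, for some $s_0$. Hence $R\Gamma(\bR,\mathcal R_u)=R\Gamma([-s_0,s_0],\mathcal R_u)$ is locally constant in $u$. It vanishes at the start of the path, and therefore at the end.

\smallskip
{\it Step 3: the other maps.} The third map in (\ref{eqThree}) is treated in the same way, without the variable $s$. Critical points contribute nothing, because the exponents there lie in $\mathsf E$. For the second map, the third case does not occur for $\cB[\chi_{0,0}]$. So the direct image of $\cF\otimes\cB[\chi_{0,0}]$ on $\bR_s$ is constant, and we may restrict to $s=0$. There $\epsilon$ is an isomorphism of sheaves, since on each piece meeting the support of $\chi_0$ exactly one $\gamma$ satisfies $f_j+\gamma=F_0$.
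\end{proof}

\subsection{Proof of Theorem \ref{thrmRot}}
Arrange that Proposition \ref{propComp} holds for the given kernels, and for $L\boxtimes L^\vee$ with the constant sheaf on the diagonal. The latter case concerns the bands of endomorphisms. We may assume $\delta\notin\mathsf E$.

\smallskip
{\it Step 1: corrections.} Consider \v Cech cochains on refinements of the cover $U_i\times\bR$. Call a cochain bounded if it involves finitely many $[\gamma]$ in all. A lift of level $n$ is a bounded cochain $g$ of maps $V_{i'}[\Gamma]\to V_i[\Gamma]$ representing $\bar g$, together with local isometries $\iota:V_i\to L$ over $s=0$ congruent to the given ones modulo norm $>\delta$, such that
$$o_{012}=g_{01}g_{12}-g_{02}\quad\text{and}\quad e_{01}=\epsilon(g_{01})-\iota_0^{-1}\iota_1$$
have norm $>n\delta$. Proposition \ref{propFirst} gives a lift of level one.

In the band $(n\delta,(n+1)\delta]$ of endomorphisms, $o$ is a bounded cocycle and $\epsilon(o)=de$. Apply Proposition \ref{propComp} in degrees two and one. After a refinement, $o=dw$ and $e=\epsilon(w)+dw'$, with $w$ bounded. Then $g-w$ and $\iota(1+w')$ form a lift of level $n+1$. We may index all covers by the points of $Y$, the member indexed by $y$ being a neighborhood of $y$ which shrinks with $n$.

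\smallskip
{\it Step 2: the limit.} Let $A_s$ be the completion of $K[\Gamma]$ for $v_s$. It is a valued domain. Multiply the maps $g$ of level $n$ along a path of length $l$ in $X\times\{s\}$. The norms in the charts have a Lipschitz constant $\ell$, locally uniform in $s$. So the product is independent of the subdivision, and unchanged on passing to a higher level, up to errors of norm $>n\delta-\ell l$. The same holds for homotopies through paths of length at most $l$. The products therefore converge to the parallel transport of a local system $\bL_s$ of free $A_s$-modules.

Applying this estimate to short paths shows that $\bL_s$ is locally isometric to the charts. So it has a harmonic norm with invariant $\zeta_sh(L)$. It also shows that the transition maps of $\bL_s$ agree locally with those of level $n$ modulo norm $>(n-1)\delta$. The $\iota$ converge to an isomorphism $\bL_0\otimes_\epsilon K\simeq L$.

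For a fixed loop and level, one chain of charts serves for all nearby values of $s$. So in the characteristic polynomial of the monodromy of $\bL_s$, the coefficient of each $[\gamma]$ is a locally uniform limit of locally constant functions of $s$ with values in $K[T]$. It is therefore constant. Thus the value of a trace polynomial at $\bL_s$ is a formal series independent of $s$.

Let $L_0$ and $L'$ be $\bL_0$ and $\bL_s$ over the fraction fields. This proves (2) and (3), for the dense set of numbers $\zeta=1+sc$.

\smallskip
{\it Step 3: cohomology.} Let $\cF$ be one of the kernels, and let $\bM$ and $M$ be the corresponding tensor constructions on $\bL_0$ and $L$. A lift of high level defines bands on $Y$ of any given width. They are iterated extensions of thin bands, compatibly with the systems $\cB^\Phi$. So Proposition \ref{propComp} holds for them. In particular, for all $n$,
$$H^*(\cF\otimes\bM_{>\delta}/t^n)\to H^*(\cF\otimes M_{>\delta}/t^n)$$
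is surjective.

Choose a triangulation adapted to $\cF$. Choose a subsheaf $\bM'\subset\bM$ containing $\bM_{>\delta}$ which, on each open simplex, is a constant free lattice over the noetherian ring $k[\Gamma][[t]]$. Let $M'=\epsilon(\bM')$. Let $\kappa\in H^*(\cF\otimes M')$ come from $M_{>\delta}$. Modulo each $t^n$, it lifts to $H^*(\cF\otimes\bM'/t^n)$.

The complex $R\Gamma(\cF\otimes\bM')$ is perfect, so its cohomology has bounded $t$-torsion. Hence $\kappa$ lies in the $t$-adic closure of the image of $H^*(\cF\otimes\bM')$. This image is closed, being a submodule of a finite $k[[t]]$-module. After inverting $t$, we find that $H^*(\cF\otimes\bM)\to H^*(\cF\otimes M)$ is surjective in all degrees. By Nakayama's lemma, a minimal model of $R\Gamma(\cF\otimes\bM)$ at the kernel of $\epsilon$ has zero differentials. This proves (1). \qed

\subsection{Proof of Theorem \ref{thrmB}}\label{subB}
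Now $k$ is algebraically closed. Let $Z$ be a component of the closure of a jump set, and let $j_e$ be the generic values on $Z$ of the jump functions $J_e$ involved. By semicontinuity, $Z$ is a component of $\bigcap_e\{J_e\ge j_e\}$. Let $F_i$ be trace polynomials defining $Z$. Let $G$ be one which vanishes on the other components but not on $Z$. The $GF_i$ vanish at every local system with all $J_e\ge j_e$, semi-simple or not. The kernels and this statement descend to a finitely generated ring $A\subset k$.

Let $L$ be a semi-simple curve point of $Z$ with $G(L)\neq0$, and let $\zeta\in\bC^*$. After enlarging $A$, it is a limit of semi-simple local systems $L_n$ over fields $\mathbb F_q((t))$, as in \ref{subLim}. They satisfy $J_e\ge j_e$ and $G\ne0$. By Theorem \ref{thrmRot}, there are $L'_n$ with $F_i(L_n')=0$ and $h(L_n')=\zeta_nh(L_n)$, with $\zeta_n$ as close to $\zeta$ as we like. Their ultralimit is a valued point of $Z$. Such points $L$ are dense, and $\Trop(Z)$ is closed. So $\Trop(Z)$ is $\bC^*$-invariant in the Hitchin base of $X$.

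The branch loci of the spectral varieties of rank $r$ form a bounded family of proper subvarieties of $X$. A general curve $C$ of large degree lies in none of them, so $h$ commutes with restriction to $C$. Since $\pi_1(C)$ surjects onto $\pi_1(X)$, restriction is finite and injective on moduli spaces. Theorem \ref{thrmC} now applies to the image of $Z$. \qed

\section{Other results}

\subsection{Proof of Corollary \ref{corEven}}
A spectrally linear variety has even dimension, so the first claim follows from Theorem \ref{thrmB}. For the second, take a curve in $X$ whose fundamental group surjects onto $\pi_1(X)$. Let $C$ be a finite cover of it, possibly ramified, on which the local monodromies become unipotent. The image of $\pi_1(C)$ has finite index, so pullback is finite on moduli spaces and preserves dimensions. Apply Theorem \ref{thrmA}. If a component $Z$ of the closure of the given set pulls back into a larger component, the proof in \ref{subA1} still applies to $f^*Z$, because it uses only the algebraicity of $f^*Z$ in $\cM_{\rm DR}$, which follows from that of the components of an absolute set \cite{BW,BBT}. \qed

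\subsection{Rank one}\label{subOne}
Let $r=1$ and let $Z$ be spectrally linear. Under $\cA\simeq H^1(\bar C,\bR)$, the set $\Trop(Z)$ is the usual tropical fan. Being complex algebraic, it is a finite union of complex linear subspaces. It is connected through real codimension one \cite[\S3.3]{MS}, so it is a single rational subspace. The image of $Z$ in the corresponding quotient torus has tropicalization $\{0\}$, and so is a point. Hence $Z$ is a translated subtorus, and $\ini_bZ=Z$.

Now let $S\subset\mb(X,1)(\bC)$ be absolute $\bar\bQ$-constructible, with $X$ any smooth variety. By Theorem \ref{thrmA}, torsion points are dense in each $S_n$. By \cite[\S1.4]{BBT} they are dense in $S$, and by \cite{Lau} the closure $\bar S$ is a finite union of torsion-translated subtori. The set $\bar S\setminus S$ is again absolute, and induction on the dimension gives \cite[Theorem 1.3.1]{BW}.

\end{document}
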